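\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{CorA}{Corollary A}
\newtheorem*{CorB}{Corollary B}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Almost all finite Lie rings]{Almost All Finite Lie Rings and Lie Algebras\\ Are Nilpotent of Class Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give asymptotic formulas for the number of Lie algebras of dimension $n$ over a finite field of any characteristic and for the number of Lie rings of order $p^n$. In both cases almost all of them are nilpotent of class two. It follows that almost all finite Lie rings have order a power of $2$.
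\end{abstract}

\maketitle

\section*{Introduction}

How many finite Lie rings are there, and what does a typical one look like? The following theorem answers both questions, for Lie rings and for Lie algebras over finite fields.

\begin{Main}
Let $f(n)$ be the number of isomorphism classes of
\begin{itemize}
\item[(A)] Lie algebras of dimension $n$ over $\F_q$ (in this case put $e=0$), or
\item[(B)] Lie rings of order $p^n$, $p$ prime (in this case put $q=p$ and $e=1$).
\end{itemize}
Then the following hold as $n\to\infty$, uniformly in $q$.
\begin{itemize}
\item[(1)] The proportion of classes that are not of Frattini class two is at most $q^{-(2/9-o(1))n^2}$. In case {\rm(A)} the constant $2/9$ is sharp, even for the classes that are not nilpotent.
\item[(2)] For an absolute constant $c>0$,
\[
f(n)=\bigl(1+O(q^{-cn^2})\bigr)\,(q-1)^{1-e}\sum_{r+s=n}\frac{q^{\,s\binom r2+ers}}{|\GL_r(q)|\,|\GL_s(q)|}.
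\]
\item[(3)] $\log_q f(n)$ equals $\frac2{27}n^3-\frac23n^2+O(n)$ in case {\rm(A)}, and $\frac2{27}n^3-\frac49n^2+O(n)$ in case {\rm(B)}.
\end{itemize}
\end{Main}

A Lie algebra $L$ has \emph{Frattini class two} if $[L,L]$ is central. A Lie ring $L$ of order $p^n$ has Frattini class two if $[L,L]+pL$ is central and annihilated by $p$. Abelian objects are not excluded. The theorem has two consequences.

\begin{CorA}
Among the isomorphism classes of Lie rings of order at most $x$, the proportion that have order $2^{\lfloor\log_2x\rfloor}$ and Frattini class two tends to $1$ as $x\to\infty$.
\end{CorA}

\begin{CorB}
Among the isomorphism classes of restricted Lie algebras of dimension $n$ over $\F_q$, the proportion whose derived algebra is central tends to $1$ as $n\to\infty$.
\end{CorB}

The corresponding questions for groups have a long history. Higman \cite{Hi} and Sims \cite{Si} showed that there are $p^{2n^3/27+O(n^{8/3})}$ groups of order $p^n$. Newman and Seeley reduced the error term to $O(n^{5/2})$ (see \cite{BNV}). Pyber \cite{Py} extended the upper bound to all finite groups, using the classification of the finite simple groups. Associative rings were counted by Kruse and Price \cite{KP} and by Blackburn and McLean \cite{BM}. Recently Li and Qiao \cite{LQ} obtained almost tight estimates for $p$-groups, deduced that $2$-groups dominate among finite groups, and announced similar estimates for associative rings.

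For Lie algebras, the closest earlier result is due to Neretin \cite{N}: complex Lie algebras of dimension $n$ depend on $\frac2{27}n^3+O(n^{8/3})$ parameters. Poonen \cite{Po} treated commutative algebras in the same spirit. We know of no earlier count of Lie algebras in prime characteristic, or of finite Lie rings, that admits non-nilpotent objects and has even the correct leading term. The usual reductions to the nilpotent case are not available here. The theorems of Lie and Levi fail, and the simple algebras have been classified only for $p>3$ (see \cite{PS}). Our proof uses no structure theory. From Sims \cite{Si} we take the idea that a small set of generators should account for most of the structure constants.

The paper has three sections. The first contains two lemmas of linear algebra. In the second we attach to each algebra a \emph{defect}, which vanishes exactly for Frattini class two, and we count the algebras of small defect and certain extensions of them. In the third we show that all remaining algebras are negligible in number, and we complete the proofs.

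\section{Linear Algebra}

\subsection{General assumptions and notation}

We treat the two cases together. Put $R=\F_q$ and $\pi=0$ in case (A), and put $R=\Z_p$ and $\pi=p$ in case (B). Let $\F=R/\pi R$. An \emph{algebra} is a Lie algebra over $R$ of finite length, and algebras are counted up to isomorphism. We write $\ell$ for length. The \emph{rank} of a homomorphism of modules is the length of its image. Logarithms are to base $q$ unless otherwise indicated. All implied constants, and all thresholds in the phrase ``for large $n$'', are independent of $R$.

We use the following facts freely. They follow from duality and the theory of elementary divisors.
\begin{itemize}
\item[(i)] There are at most $2^n$ modules of length $n$, and $|\Hom(A,B)|\le q^{\ell(A)\ell(B)}$.
\item[(ii)] A module of length at most $n$ has at most $q^{dn}$ submodules of length $\le d$, at most $q^{dn}$ of colength $\le d$, and at most $q^{2dn}$ endomorphisms of rank $\le d$.
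\item[(iii)] A submodule of colength $\le d$ in $R^r$ contains $r-d$ members of some basis of $R^r$.
\end{itemize}

For an algebra $L$, let $\mathcal D(L)$ consist of the maps $\ad y$ $(y\in L)$ and multiplication by $\pi$. For $D\in\mathcal D(L)$ and $u,v\in L$ we have
\begin{equation}\label{leib}
D[u,v]=[Du,v]+[u,Dv]\ \text{ if } D=\ad y,\qquad D[u,v]=[Du,v]\ \text{ if } D=\pi .
\end{equation}
Let $W(L)$ be the common kernel of the maps in $\mathcal D(L)$, and put
\[
P(L)=[L,L]+\pi L+W(L),\qquad \delta(L)=\ell\bigl(P(L)/W(L)\bigr).
\]
We call $\delta(L)$ the \emph{defect} of $L$. It is zero exactly when $L$ has Frattini class two.

Finally, set
\[
h(r,s)=s\tbinom r2+ers,\qquad \varphi(r,s)=h(r,s)-r^2-s^2,\qquad M(n)=\max_{r+s=n}\varphi(r,s).
\]
If $r=\frac23n+x$ and $s=n-r$, then
\begin{equation}\label{cubic}
\tfrac12sr^2=\tfrac2{27}n^3-\tfrac12x^2(n+x),\qquad n+x\ge n/3 .
\end{equation}
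Hence the maximum $M(n)$ is attained with $x=O(1)$, and
\begin{equation}\label{M}
M(n)=\tfrac2{27}n^3-\bigl(\tfrac23-\tfrac29e\bigr)n^2+O(n).
\end{equation}
In particular, for $1\le d\le n$,
\begin{equation}\label{diff}
M(n)-M(n-d)=\tfrac2{27}\bigl(n^3-(n-d)^3\bigr)+O(dn).
\end{equation}

\subsection{Operators that are close to scalars}

Let $\mathcal T$ be a set of operators on an $\F$-space $V$. A \emph{system of $j$ pairs} for $\mathcal T$ is a linearly independent sequence $x_1,T_1x_1,\dots,x_j,T_jx_j$ with $T_i\in\mathcal T$. For a single operator $T$, put $\rho(T)=\min_{a\in\F}\operatorname{rank}(T-a)$.

\begin{Lem}\label{pairs}
\begin{itemize}
\item[(a)] Let $U$ be the span of a system of pairs for $\mathcal T$ that cannot be extended. If $\dim V/U\ge2$, then for each $T\in\mathcal T$ there is $a\in\F$ with $(T-a)V\subseteq U$.
\item[(b)] If $\dim V\ge2$, every operator $T$ has a system of at least $\rho(T)/3$ pairs.
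\end{itemize}
\end{Lem}

\begin{proof}
(a) For $x\notin U$ we have $Tx\equiv a_xx \pmod U$ for some $a_x\in\F$. If $x,y$ are independent modulo $U$, then $a_x=a_{x+y}=a_y$. Since $\dim V/U\ge 2$, the scalar $a_x$ does not depend on $x$. The vectors outside $U$ span $V$, and (a) follows.

(b) Take a system of $j$ pairs that cannot be extended. Either $\rho(T)\le 2j$ by (a), or $j\ge1$ and $\rho(T)\le\dim V\le 2j+1$.
\end{proof}

\subsection{Bilinear maps}

The next lemma is a qualitative relative of the known comparisons between ranks of tensors (compare \cite{AKZ}, \cite{CM}). We give a direct proof.

\begin{Lem}\label{bil}
For every $m\ge1$ there is a number $c(m)$, independent of $\F$, such that every bilinear map $\beta:V\times V\to W$ of finite-dimensional $\F$-spaces satisfies one of the following:
\begin{itemize}
\item[(a)] there are $u_1,\dots,u_m,w_1,\dots,w_m\in V$ for which the $m^2$ vectors $\beta(u_i,w_k)$ are linearly independent;
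\item[(b)] $\beta(V',V')\subseteq I$ for some subspaces $V'\subseteq V$ and $I\subseteq W$ with $\dim V/V'\le c(m)$ and $\dim I\le c(m)$.
\end{itemize}
\end{Lem}

\begin{proof}
Write $\rk u$ for the rank of $\beta(u,\cdot)$, and put $N_i=3^{m-i}m^2$. Let $i\le m$ be maximal such that some $i$-dimensional subspace $U$ has $\rk u\ge N_i$ for all nonzero $u\in U$.

Suppose $i=m$. Assume that $w_1,\dots,w_k$ with $k<m$ have been chosen so that $J=\sum_{l\le k}\beta(U,w_l)$ has dimension $km$. For each nonzero $u\in U$, the vectors $w$ with $\beta(u,w)\in J$ form a subspace of codimension at least $m^2-km\ge m$. These $q^m-1$ subspaces do not cover $V$. Take $w_{k+1}$ outside all of them. Continuing in this way, we obtain (a).

Suppose $i<m$, and let $T=\{t\in V\mid \rk t<N_{i+1}\}$. The maximality of $i$ gives $V=U+T$. If $t,t'\in T$ and $t+t'=u+t''$ with $u\in U$ and $t''\in T$, then $\rk u<3N_{i+1}=N_i$, so $u=0$. Thus $T$ is a subspace of codimension less than $m$. Its elements have $\rk t<N:=N_0$.

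For as long as possible, choose $t_l\in T$, $x_l\in V$ and $\mu_l\in W^*$ such that
\[
\mu_l\beta(t_l,x_l)=1,\qquad\text{and}\qquad \beta(t_k,x_l)=0,\quad \mu_l\beta(t_k,V)=0\quad\text{for }k<l .
\]
Suppose this can be done $N$ times. Put $t=\sum\epsilon_kt_k$ and
\[
\Delta_l=\det\bigl(\mu_a\beta(t,x_b)\bigr)_{l\le a,b\le N},\qquad \Delta_{N+1}=1.
\]
Then $\Delta_l$ equals $\epsilon_l\Delta_{l+1}$ plus a function of $\epsilon_{l+1},\dots,\epsilon_N$. So we may choose $\epsilon_N,\dots,\epsilon_1\in\{0,1\}$ in turn to make every $\Delta_l$ nonzero. This gives $\rk t\ge N$, a contradiction.

The process therefore stops after fewer than $N$ steps. Since it has stopped, (b) holds with
\[
V'=T\cap\bigcap_k\ker\beta(t_k,\cdot),\qquad I=\sum_k\beta(t_k,V),\qquad c(m)=m+N^2. \qedhere
\]
\end{proof}

\section{Algebras of Small Defect}

\subsection{Defect zero}

Let $V$ and $W$ be $\F$-spaces of dimensions $r$ and $s$. The group $G=\GL(V)\times\GL(W)$ acts on the space
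\[
H=\Hom(\Lambda^2V\oplus V^{\oplus e},W),
\]
which has dimension $h(r,s)$. Let $\omega(r,s)$ be the number of orbits, and let $\omega_0(r,s)$ be the number of orbits of surjective maps.

An algebra $L$ of defect zero gives such a surjective map, with $W=[L,L]+\pi L$ and $V=L/W$, by means of the bracket and multiplication by $\pi$. The orbit determines $L$, and every orbit of surjective maps occurs. So the number of algebras of length $n$ and defect zero is
\[
g(n)=\sum_{r+s=n}\omega_0(r,s).
\]
The following estimate is of a familiar kind (compare \cite{HM}).

\begin{Lem}\label{orbits}
If $r,s\ge n/4$ and $r+s\le n$, then both $\omega(r,s)$ and $\omega_0(r,s)$ equal
\[
\bigl(1+O(q^{-n^2/600})\bigr)\,(q-1)^{1-e}\,q^{h(r,s)}/|G| .
\]
In particular, $\log\omega(r,s)\le\varphi(r,s)+O(1)$.
\end{Lem}

\begin{proof}
Let $n$ be large. The kernel $G_0$ of the action consists of the scalar pairs $(a,a^2)$ if $e=0$, and is trivial if $e=1$. The proportion of elements of $H$ that are not surjective is at most $q^{s-\binom r2}$. By the orbit-counting lemma, it suffices to show that the elements outside $G_0$ have at most $q^{h(r,s)-n^2/600}$ fixed points in total.

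Let $(A,B)\notin G_0$, and put $\rho=\max(\rho(A),\rho(B))$. There are fewer than $q^2$ such pairs with $\rho=0$, and each has a fixed space of codimension at least $rs$.

Now let $\rho\ge1$, and put $S=\Lambda^2A$. The component $\beta:\Lambda^2V\to W$ of a fixed point satisfies $B\beta=\beta S$. A system of $j$ pairs for $S$ turns this equation into $js$ independent linear conditions on $\beta$. A system of $j$ pairs for the transpose of $B$ gives $j\binom r2$ such conditions. By Lemma \ref{pairs}(b), the fixed space has codimension at least
\[
\max\Bigl(\tfrac13s\,\rho(S),\ \tfrac13\tbinom r2\rho(B)\Bigr).
\]

To bound $\rho(S)$, take a system $x_1,Ax_1,\dots,x_j,Ax_j$ with $\rho(A)/5\le j\le r/4$. Put $\bar V=V/\langle x_1,\dots,x_j\rangle$. For any $a\in\F$, the images in $\Lambda^2\bar V$ of the vectors $(S-a)(x_i\wedge v)$, $v\in V$, span $\sum_i\overline{Ax_i}\wedge\bar V$. Hence
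\[
\rho(S)\ge j(r-2j)\ge r\rho(A)/10 .
\]
The fixed space therefore has codimension at least $\rho n^2/500$. At most $q^{2+4\rho n}$ pairs $(A,B)$ have a given value of $\rho$. Summing over $\rho$ gives the required bound.

The last assertion holds because $|\GL_r(q)|\ge q^{r^2}/4$.
\end{proof}

If $r+s=n$ and $\min(r,s)<n/4$, then $h(r,s)\le\frac9{128}n^3+O(n^2)$ by \eqref{cubic}. Since $\frac9{128}<\frac2{27}$, these terms contribute only to the error. We have proved the following.

\begin{Pro}\label{zero}
The formula in part {\rm(2)} of the Main Theorem holds with $g(n)$ in place of $f(n)$. Moreover, $\log g(n)=M(n)+O(n)$.
\end{Pro}

\subsection{Positive defect}

Each unit of defect uses up one unit of length, but it contributes few parameters.

\begin{Pro}\label{small}
There are absolute constants $C,\tau_0>0$ with the following property. For $0<\tau\le\tau_0$ and large $n$, the number of algebras of length $n$ with $1\le\delta(L)\le\tau n$ is at most $q^{M(n)-(2/9-C\tau)n^2}$.
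\end{Pro}

\begin{proof}
Write $W=W(L)$, $P=P(L)$, $\delta=\delta(L)$, $s=\dim W$ and $r=\dim L/P$. Then $n=r+s+\delta$. For $D\in\mathcal D(L)$, let $Y_D=\{u\in L\mid Du\in W\}$. This submodule has colength at most $\delta$, because $DL\subseteq P$.

Choose $c_1,\dots,c_\delta$ generating $P$ modulo $W$, each of the form $[u,v]$ or $\pi v$. The map $\ad[u,v]$ vanishes on $Y_{\ad u}\cap Y_{\ad v}$, and $\ad(\pi v)$ vanishes on $Y_\pi$. So each $\ad c_i$ has rank at most $2\delta$.

Let $Q$ be the submodule generated by the $c_i$, and write $W=(Q\cap W)\oplus W_1$ with $\dim W_1=s_1$. Then $P=Q\oplus W_1$. Since $Q\cap W$ is generated by $\delta$ elements, we have $s-s_1\le\delta$ and $\ell(Q)\le2\delta$.

Let $v_1,\dots,v_r\in L$ lift a basis of $L/P$. The $W_1$-components of the elements $[v_a,v_b]$ and $\pi v_a$ define a map $\Lambda^2\F^r\oplus(\F^r)^{\oplus e}\to W_1$. Changing the $v_a$ by a matrix in $\GL_r(R)$, and changing the basis of $W_1$, transforms this map by the action of $G$. We may therefore assume that it is a fixed representative of its orbit. There are $\omega(r,s_1)$ choices for it. The algebra $L$ is then determined by the following further data.
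\begin{itemize}
\item[(a)] The module $Q$, its generators $c_i$, its submodule $Q\cap W$, and the $Q$-components of the $\pi v_a$. There are $q^{O(\delta n)}$ possibilities, and they determine $L$ as a module.

\item[(b)] The maps $\ad c_i$. There are at most $q^{4\delta^2n}$ possibilities.

\item[(c)] The bracket modulo $W$. We claim that there are $q^{O(\delta^2n)}$ possibilities. By a character we mean an $R$-linear map into $\F$ in case (A), and into $\mathbb Q_p/\Z_p$ in case (B). The characters $\mu\circ D$, with $D\in\mathcal D(L)$ and $\mu$ a character of $L$, have common kernel $W$. Hence $\delta$ of them separate the points of $P/W$. Their restrictions to $P/W$ can be chosen in at most $q^{\delta^2}$ ways.

By \eqref{leib}, the alternating form $\mu D[\,\cdot\,,\cdot\,]$ vanishes on $Y_D\times Y_D$. Such a form is determined by $Y_D$, by $\delta$ generators of $L$ modulo $Y_D$, and by the characters obtained by pairing with these generators. So there are at most $q^{3\delta n}$ choices for each of the $\delta$ forms, which proves the claim.

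\item[(d)] The $Q$-components of the $[v_a,v_b]$. By (c) they are already known modulo $Q\cap W$, so there are at most $q^{(s-s_1)\binom r2}$ possibilities.
\end{itemize}
For given $r,s,s_1,\delta$, the logarithm of the number of algebras is thus at most
\begin{equation}\label{count}
\log\omega(r,s_1)+(s-s_1)\tbinom r2+O(\delta^2n).
\end{equation}

Let $\tau_0\le1/100$ be small. If $\min(r,s)<0.26n$, we use the trivial bound $\omega(r,s_1)\le q^{h(r,s_1)}$. By \eqref{cubic}, the quantity \eqref{count} is then less than $0.072n^3$, and $0.072<2/27$.

Otherwise $r,s_1\ge n/4$. By Lemma \ref{orbits}, the quantity \eqref{count} is at most
\[
\varphi(r,s)+O(\delta^2n)\le M(n-\delta)+O(\tau\delta n^2).
\]
By \eqref{diff}, we have $M(n-\delta)\le M(n)-(\frac29-\tau)\delta n^2$ for large $n$. Since $\delta\ge1$ and there are $O(n^3)$ choices of the parameters, the result follows.
\end{proof}

\subsection{Extensions by a derivation}

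\begin{Pro}\label{ext}
Let $N$ be an algebra of length $n-1$, and let $W=W(N)$. Consider the algebras $L=N+Rt$ in which $N$ is an ideal of colength one, and in which $\ad t-1$ on $N/W$ and $\ad t-2$ on $W$ both have rank at most $k$. There are at most $q^{6kn+n}$ of them.
\end{Pro}

\begin{proof}
The algebra $L$ is determined by the derivation $T=\ad t|_N$ and the element $\pi t\in N$. It suffices to show that the possible $T$ fall into at most $q^{6kn}$ conjugacy classes under the automorphisms of $N$.

There are at most $q^{4kn}$ choices for the maps that $T$ induces on $N/W$ and on $W$. Two derivations that induce the same maps differ by an element of $E=\Hom(N/P(N),W)$.

For $\phi\in E$, the map $1+\phi$ is an automorphism of $N$ with inverse $1-\phi$. Conjugation by it adds to $T$ the element
\[
\phi T-T\phi=-\phi+\phi(T-1)-(T-2)\phi .
\]
As linear functions of $\phi\in E$, the last two terms have rank at most $kn$ each. So the elements $\phi T-T\phi$ form a subspace of codimension at most $2kn$ in $E$. Each choice of induced maps therefore accounts for at most $q^{2kn}$ classes.
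\end{proof}

\section{The Structure of a Typical Algebra}

\subsection{A subalgebra with few generators}

\begin{Pro}\label{gen}
Let $\varepsilon>0$, and let $n$ be large. Every algebra $L$ of length $n$ has a subalgebra $K$, generated by at most $\varepsilon n$ elements, and a submodule $X$ such that
\[
L=K+X,\qquad [X,X]\subseteq K .
\]
\end{Pro}

\begin{proof}
Fix an integer $m\ge4/\varepsilon$, and let $c=c(m)$ be as in Lemma \ref{bil}. Start with the zero subalgebra. Whenever there are $k$ elements, $1\le k\le2m$, whose adjunction increases the length of the subalgebra by at least $km/2$, adjoin them. The final subalgebra $B$ has at most $2n/m$ generators. It contains $\pi^mL$, and no $2m$ elements increase its length by $m^2$ or more.

We construct submodules $X_i$ and $I_i\supseteq B$ for $0\le i\le m$ such that
\begin{itemize}
\item $X_i$ has colength at most $ic$,
\item $I_i/B$ is generated by at most $ic$ elements, and
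\item $[X_i,X_i]\subseteq I_i+\pi^iL$.
\end{itemize}
Start with $X_0=L$ and $I_0=B$. Given $X_i$ and $I_i$, the bracket induces a bilinear map on $X_i/\pi X_i$ with values in $(I_i+\pi^iL)/(I_i+\pi^{i+1}L)$. Alternative (a) of Lemma \ref{bil} would give $2m$ elements that increase the length of $B$ by at least $m^2$. So alternative (b) holds, and it supplies $X_{i+1}$ and $I_{i+1}$.

Put $X=X_m$, so that $[X,X]\subseteq I_m$. Let $K$ be generated by $I_m$ and by at most $mc$ elements that generate $L$ modulo $X$. Then $K$ needs at most $2n/m+2mc\le\varepsilon n$ generators.
\end{proof}

\subsection{Frames and rare conditions}

Fix $\theta$ with $0<\theta\le1/100$. Put $\varepsilon=\theta/100$ and $j=\lceil\theta n\rceil$. Let $n$ be large, so that in particular $j\le n/80$. For each algebra $L$ of length $n$, choose $K$ and $X$ as in Proposition \ref{gen}, and put
\[
s=\ell(K),\qquad V=L/(K+\pi L),\qquad r=\dim V .
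\]
A \emph{basis} will mean a sequence $v_1,\dots,v_r\in X$ whose image is a basis of $V$. Such a sequence generates the module $L$ modulo $K$.

The \emph{frame} of $L$ consists of the underlying module, the submodule $X$, and a list of $\lfloor\varepsilon n\rfloor$ generators of $K$ together with their adjoint maps on $L$. There are at most $q^{\varepsilon n^3+O(n^2)}$ frames. Because $\ad[x,y]=[\ad x,\ad y]$, the frame determines $K$ and the map $\ad y$ for every $y\in K$.

The algebra is therefore determined by its frame, a basis, and the \emph{array} of elements $[v_a,v_b]\in K$ with $a<b$. There are $q^{s\binom r2}$ possible arrays, and $s\binom r2\le\frac2{27}n^3$.

Call a condition \emph{rare} if, for the algebras that satisfy it, the frame and $O(n)$ auxiliary elements of $L$ (including a basis) leave at most $q^{(2/27-\theta/20)n^3}$ possible arrays. For large $n$, at most $q^{(2/27-\theta/30)n^3}$ algebras satisfy one of a bounded number of rare conditions.

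\subsection{The structure theorem}

\begin{Thm}\label{structure}
For large $n$, all but at most $q^{(2/27-\theta/30)n^3}$ algebras $L$ of length $n$ have an ideal $N$ of colength at most one with the following properties, where $W=W(N)$:
\begin{itemize}
\item[(a)] $\delta(N)\le4j$ and $\dim W\le\frac25n+2j$;
\item[(b)] if $N\neq L$, there is $t\notin N$ such that $\ad t-1$ on $N/W$ and $\ad t-2$ on $W$ both have rank at most $4j$.
\end{itemize}
\end{Thm}

\begin{proof}
In each step we discard the algebras that satisfy a rare condition.

\medskip\noindent\emph{Step 1. The sizes of $K$ and $V$.}
By \eqref{cubic}, the conditions $s<n/4$ and $s>2n/5$ are rare. So is the condition $r+s\le n-j$, since it gives $s\binom r2\le\frac2{27}(n-j)^3$. We may thus assume that
\[
n/4\le s\le2n/5,\qquad \ell\bigl((K+\pi L)/K\bigr)<j .
\]
Then $s(r-2j)\ge n^2/8$ and $\binom{r-4j}2\ge n^2/8$. Consequently a condition is rare if it lowers the logarithm of the number of arrays by $js(r-2j)$ or by $j\binom{r-4j}2$.

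\medskip\noindent\emph{Step 2. The action of $K$ on $V$.}
Suppose that the operators induced on $V$ by $\ad K$ have a system of $j$ pairs. Then there are $y_i\in K$ and a basis beginning with $x_1,x_1',\dots,x_j,x_j'$ such that $x_i'-[y_i,x_i]\in K$. Take this basis and the $y_i$ as auxiliary elements.

The frame and the entries of the array that involve $x_i$ determine $\ad x_i$. They therefore determine $\ad[y_i,x_i]$ and $\ad x_i'$. So the $j(r-2j)$ entries pairing some $x_i'$ with one of the last $r-2j$ basis elements are determined by the others. This condition is rare.

By Lemma \ref{pairs}(a), we may now assume that there are a submodule $K'\supseteq K+\pi L$ with $\ell(K'/K)<3j$ and an $R$-linear map $a:K\to\F$ such that
\[
[y,x]\equiv a(y)x\pmod{K'}\qquad(y\in K,\ x\in L).
\]
The map $a$ vanishes on $K\cap X$, because $[X,X]\subseteq K$. Extend it to $L$ by setting $a(X)=0$. Then
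\begin{equation}\label{star}
[x,y]\equiv a(x)y-a(y)x\pmod{K'}\qquad(x,y\in L).
\end{equation}
Substituting \eqref{star} into the Jacobi identity gives
\[
a([y,z])\,x+a([z,x])\,y+a([x,y])\,z\in K'.
\]
Since $\dim L/K'\ge3$, we may choose $x\notin K'+Ry+Rz$, and we conclude that $a([y,z])=0$. Thus $N=\ker a$ is an ideal of colength at most one. It contains $X$, and $[N,N]+\pi N\subseteq K'$. Put $W=W(N)$.

\medskip\noindent\emph{Step 3. Most of $K$ lies in $W$.}
Fix a basis. Together with $K\cap N$, it generates the module $N$. Consider multiplication by $\pi$ and the maps $\ad y$, where $y$ is a basis element or lies in $K\cap N$. Suppose that their common kernel in $K$ has colength at least $j$ in $K$. Then we can choose $D_1,\dots,D_k$ among them, with $k\le j$, such that the last of the submodules
\[
K_0=K,\qquad K_i=K_{i-1}\cap\ker D_i
\]
has colength at least $j$ in $K$. The basis and the elements $y$ defining the $D_i$ serve as auxiliary elements.

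First record all entries of the array that involve a basis element used in some $D_i$. This determines every $D_i$. Let $r'\ge r-j$ be the number of remaining basis elements, and map $R^{r'}$ to $X$ by means of them. The unrecorded entries form an alternating bilinear map $b:R^{r'}\times R^{r'}\to K$.

Since $D_iX\subseteq K'$, the vectors of $R^{r'}$ that $D_i$ sends into $K$ form a submodule of colength at most $3j$. It contains a direct summand $Y_i$ of $R^{r'}$ that is free on $r-4j$ generators. By \eqref{leib}, the restriction of $D_i\circ b$ to $Y_i\times Y_i$ is determined by $D_i$ and the frame. The possible maps $b$ therefore lie in one coset of the group
\[
\Gamma=\{\,b\mid D_ib(Y_i,Y_i)=0\ \text{ for }1\le i\le k\,\}.
\]

Filter $\Gamma$ by the subgroups of maps with values in $K_i$. The $i$th quotient embeds in the group of alternating maps into $K_{i-1}/K_i$ that vanish on $Y_i\times Y_i$. Hence
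\[
\log|\Gamma|\le s\tbinom{r'}2-j\tbinom{r-4j}2,
\]
and the condition is rare.

We may thus assume that the common kernel has colength less than $j$ in $K$. Its intersection with $N$ lies in $W$, so $\ell(K/(K\cap W))\le j$. It follows that
\begin{equation}\label{KW}
\ell\bigl((K'+W)/W\bigr)\le4j .
\end{equation}
In particular, $\delta(N)\le4j$.

\medskip\noindent\emph{Step 4. Most of $W$ lies in $K$.}
Suppose that the image of $W$ in $V$ has dimension at least $j$. Then there is a basis $v_1,\dots,v_r$ with $v_i-k_i\in W$ for some $k_1,\dots,k_j\in K$. Take this basis and the $k_i$ as auxiliary elements. For $i\le j$ and $v\in X$ we have $[v_i,v]=[k_i,v]$, and the right side is determined by the frame. This fixes at least $j(r-j)$ entries of the array, so the condition is rare.

By Step 1, we may therefore assume that $\ell(W/(W\cap K))<2j$. This completes the proof of (a).

\medskip\noindent\emph{Step 5. The case $N\ne L$.}
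Choose $t\in K$ with $a(t)=1$. By \eqref{star}, the map $\ad t-1$ sends $N$ into $K'\cap N$. By \eqref{KW}, it has rank at most $4j$ on $N/W$.

Hence there is a basis whose first $r-4j$ members satisfy $[t,v]-v\in W$. For two such members $u,v$, the Jacobi identity gives $[t,[u,v]]=2[u,v]$. So $\binom{r-4j}2$ entries of the array lie in
\[
E=\{z\in K\mid[t,z]=2z\},
\]
which is determined by $t$ and the frame. The condition $\ell(K/E)\ge j$ is therefore rare. When it fails, Step 4 shows that $\ad t-2$ has rank less than $3j$ on $W$. This proves (b).
\end{proof}

\subsection{Completion of the proof of the Main Theorem}

Choose $\theta$ so small that $\tau=5\theta$ is at most $\tau_0$ and $C\tau<2/9$. Let $n$ be large, so that $4j\le\tau(n-1)$. By Theorem \ref{structure}, the algebras of length $n$ and positive defect fall into three families.

The first consists of the exceptions to that theorem. There are at most $q^{(2/27-\theta/30)n^3}$ of them.

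The second consists of the algebras with $N=L$. By Proposition \ref{small}, there are at most $q^{M(n)-(2/9-C\tau)n^2}$ of them.

The third consists of the algebras with $N\ne L$. By Propositions \ref{zero} and \ref{small}, there are at most $q^{M(n-1)+O(n)}$ choices for $N$. By Proposition \ref{ext} and \eqref{diff}, this family has at most $q^{M(n)-(2/9-6\tau)n^2+O(n)}$ members.

Since $\tau$ can be taken arbitrarily small,
\begin{equation}\label{final}
f(n)-g(n)\le q^{M(n)-(2/9-o(1))n^2}.
\end{equation}
Together with Proposition \ref{zero} and \eqref{M}, this gives the upper bound in (1), as well as (2) and (3).

It remains to prove sharpness in case (A). Let $N$ have dimension $n-1$ and defect zero. Let $t$ be the derivation of $N$ that acts as $2$ on $[N,N]$ and as $1$ on a complement. Then $L=\F t\ltimes N$ is not nilpotent, and $[L,L]=N$. So there are at least $g(n-1)=q^{M(n)-2n^2/9+O(n)}$ non-nilpotent Lie algebras of dimension $n$. \qed

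\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary A]
Write $f_p$ for the function $f$ in case (B). The Main Theorem, together with the trivial bound $f_p(n)\le2^np^{n^3}$ for small $n$, gives $\log_pf_p(n)\le\frac2{27}n^3+O(n)$ for all $p$ and all $n\ge1$.

A finite Lie ring is the direct product of its primary components. If $u$ is odd, every exponent in its prime factorization is at most $\log_3u$, and $(\log_23)^2>5/2$. So the binary logarithm of the number of Lie rings of odd order $u$ is at most
\[
\tfrac2{27}\cdot\tfrac25(\log_2u)^3+O(\log_2u).
\]

Let $m=\lfloor\log_2x\rfloor$. An order at most $x$, other than $2^m$, has the form $2^{m-d}u$ with $1\le d\le m$ and $u<2^{d+1}$ odd. We have
\[
\tfrac25(d+1)^3\le\tfrac12dm^2+O(1),\qquad M(m)-M(m-d)\ge\tfrac2{27}dm^2-O(dm),
\]
the second by \eqref{diff}. The Lie rings with a given $d$ therefore number at most $f_2(m)\,2^{-dm^2/27+O(dm)}$. The sum over $d$ is $o(f_2(m))$. Now apply part (1) of the Main Theorem.
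\end{proof}

\begin{proof}[Proof of Corollary B]
We are in case (A). Two $p$-maps on a Lie algebra differ by a $p$-semilinear map into its center. So a Lie algebra of dimension $n$ with center of dimension $z$ carries at most $q^{nz}$ of them. Outside the exceptions to Theorem \ref{structure}, part (a) of that theorem gives $z\le0.43n$. By \eqref{final}, for large $n$ there are at most $q^{M(n)+0.21n^2}$ restricted Lie algebras whose derived algebra is not central.

For a lower bound, choose $r,s$ attaining $M(n)$. Each surjective map $\Lambda^2V\to W$ makes $V\oplus W$ a Lie algebra in which $(\ad x)^2=0$ for all $x$. By Jacobson's theorem \cite[Chap.~V, \S7]{J}, a $p$-map may be prescribed on a basis by choosing arbitrary central values. So there are $q^{rs}$ $p$-maps that vanish on $W$ and take values in $W$.

Both the bracket and such a $p$-map factor through $V$. Hence isomorphic structures of this kind are conjugate under $G$. This yields at least
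\[
q^{M(n)+rs-O(1)}=q^{M(n)+2n^2/9-O(n)}
\]
isomorphism classes. Since $2/9>0.21$, the corollary follows.
\end{proof}

\begin{thebibliography}{BNV}

\bibitem[AKZ]{AKZ} K.~Adiprasito, D.~Kazhdan and T.~Ziegler, \emph{On the Schmidt and analytic ranks for trilinear forms}, preprint, 2021.

\bibitem[BM]{BM} S.~R.~Blackburn and K.~R.~McLean, \emph{The enumeration of finite rings}, arXiv:2107.13215.

\bibitem[BNV]{BNV} S.~R.~Blackburn, P.~M.~Neumann and G.~Venkataraman, \emph{Enumeration of Finite Groups}, Cambridge Univ. Press, 2007.

\bibitem[CM]{CM} A.~Cohen and G.~Moshkovitz, \emph{Structure vs.\ randomness for bilinear maps}, Discrete Analysis, 2022.

\bibitem[HM]{HM} G.~T.~Helleloid and U.~Martin, \emph{The automorphism group of a finite $p$-group is almost always a $p$-group}, J. Algebra \textbf{312} (2007).

\bibitem[Hi]{Hi} G.~Higman, \emph{Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. (3) \textbf{10} (1960), 24--30.

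\bibitem[J]{J} N.~Jacobson, \emph{Lie Algebras}, Interscience, New York, 1962.

\bibitem[KP]{KP} R.~L.~Kruse and D.~T.~Price, \emph{Enumerating finite rings}, J. London Math. Soc. (2) \textbf{2} (1970).

\bibitem[LQ]{LQ} Y.~Li and Y.~Qiao, \emph{From almost tight $p$-group enumeration to $2$-group domination among finite groups}, arXiv:2610.14509.

\bibitem[N]{N} Yu.~A.~Neretin, \emph{An estimate of the number of parameters defining an $n$-dimensional algebra}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987).

\bibitem[Po]{Po} B.~Poonen, \emph{The moduli space of commutative algebras of finite rank}, J. Eur. Math. Soc. \textbf{10} (2008).

\bibitem[PS]{PS} A.~Premet and H.~Strade, \emph{Simple Lie algebras of small characteristic VI. Completion of the classification}, arXiv:0711.2899.

\bibitem[Py]{Py} L.~Pyber, \emph{Enumerating finite groups of given order}, Ann. of Math. (2) \textbf{137} (1993).

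\bibitem[Si]{Si} C.~C.~Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. (3) \textbf{15} (1965).

\end{thebibliography}

\end{document}
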